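\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Kb}{\bar{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\q}{\mathfrak{q}}

\begin{document}

\title{Preperiodic points over radical extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field and let $\Gamma\subset\Kb^\times$ be a group of
finite rank with finite torsion, for instance the group of the real numbers
$2^s3^t$ with $s,t\in\Q$. We prove that every rational function of degree at
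least $2$ has only finitely many preperiodic points in the field $K(\Gamma)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and aim}
Let $R$ be the field generated by the real numbers $\sqrt[n]{2}$ and
$\sqrt[n]{3}$ for all $n\geqslant 1$. Which elements of $R$ have a finite orbit
under $x^2-1$? There are five of them:
$$0\qquad \pm1\qquad \pm\sqrt2\,.$$
This can be checked by hand because the derivative of $x^2-1$ happens to vanish
modulo $2$. For a general rational function even finiteness is unclear, since
$R$ has infinite local degree at every finite place and contains infinitely
many numbers of bounded height.

We show that finiteness holds for every rational function of degree at least
$2$, over every field obtained from a number field by adjoining compatible
roots of all orders of finitely many independent elements.

Over a number field, the finiteness of the set of preperiodic points is a
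theorem of Northcott \cite{Northcott}. His argument extends to the fields with
finitely many elements of bounded height, studied by Bombieri and Zannier
\cite{BZ}. Beyond these, Dvornicich and Zannier \cite{DZ} treated polynomials
over the maximal cyclotomic extension, and Looper \cite{Looper} treated certain
maps with bad reduction over the maximal abelian extension. Radical extensions
have mostly been studied in connection with R\'emond's conjecture \cite{Remond}
on numbers of small Weil height; see Amoroso \cite{Amoroso} and Conti,
Del Corso, Plessis and Terracini \cite{CDPT}, where the orders of the radicals
involve finitely many primes. As far as we know, finiteness of preperiodic
points in the presence of radicals of all orders was open, even for polynomials
and for the radicals of a single number.

One may ask the same question after adjoining all radicals together with all
roots of unity. We do not settle that case. Theorem~\ref{thm3} is what we can
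prove about it.

\subsection{Illustration of the results}
Let $K$ be a number field. A subgroup $\Gamma$ of $\Kb^\times$ has finite rank
if $\Gamma\otimes\Q$ has finite dimension. If $\Gamma$ contains infinitely many
roots of unity, then $x^2$ has infinitely many preperiodic points in
$K(\Gamma)$. Our main result says that this is the only obstruction:

\begin{thm}\label{thm1}
Let $K$ be a number field and let $\Gamma\subset\Kb^\times$ be a subgroup of
finite rank with finite torsion. Then every $f\in K(x)$ of degree at least $2$
has only finitely many preperiodic points in $\PP^1(K(\Gamma))$.
\end{thm}

To allow more roots of unity we exclude the maps which come from algebraic
groups. We call $f$ \emph{special} if there are an integer $n\geqslant1$, a
smooth projective curve $Y$ over $\Kb$, and non-constant morphisms
$\pi:Y\to\PP^1$ and $g:Y\to Y$ with
$$\pi\circ g=f^n\circ\pi\,,$$
such that either $Y$ has genus $1$, or $Y=\PP^1$ and $g(u)=u^{D}$ for some
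$D\in\Z$. These are the familiar power, Chebyshev and Latt\`es maps, see
\cite{Milnor}; we only use the definition.

\begin{thm}\label{thm2}
Let $K$ be a number field and let $\Gamma\subset\Kb^\times$ be a subgroup of
finite rank with only finitely many elements of prime order. If $f\in K(x)$ has
degree at least $2$ and is not special, then it has only finitely many periodic
points in $\PP^1(K(\Gamma))$.
\end{thm}

Both theorems rest on a statement about the whole Kummer closure. For a group
$G\subset K^\times$, let $K(\sqrt[n]{G})$ be the field generated by all
$n$--th roots of all elements of $G$. It contains the $n$--th roots of unity.

\begin{thm}\label{thm3}
Let $K$ be a number field, let $G\subset K^\times$ be finitely generated, and
let $\ell$ be a prime number. Suppose that $f\in K(x)$ has degree at least $2$
and is not special. Then there is an integer $t$ with the following property:
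a periodic point of $f$ which is defined over $K(\sqrt[n]{G})$ for some $n$ is
defined over $K(\sqrt[n']{G})$ for some $n'$ not divisible by $\ell^{t}$.
\end{thm}

The two main steps are complementary. Theorem~\ref{thm3} controls the radicals
whose orders are powers of one prime, and hence of finitely many primes. All
the other radicals are then handled at once: they can be embedded in a single
completion of $K$, provided that the reduction of $G$ has size prime to their
orders.

\subsection{Overview of the paper}
In Section~\ref{sec-radicals} we use Kummer theory to embed large parts of
$K(\Gamma)$ into local fields. In Section~\ref{sec-level} we attach to each
point a parameter, its level at $\ell$, and we show that a point of high level
is $\ell$--adically close to certain of its conjugates. By
Section~\ref{sec-pairs}, this forces periodic points of high level and their
conjugates to lie on curves. These curves have automorphisms of large order,
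and in Section~\ref{sec-curves} we show that this happens only for special
maps. The three theorems are proven in Section~\ref{sec-proofs}, and
Section~\ref{sec-examples} contains examples.

\subsection{Notation}
Throughout, $K$ is a number field with algebraic closure $\Kb$, and
$f\in K(x)$ has degree $d\geqslant2$. Its $n$--th iterate is $f^n$. A point $z$
is periodic if $f^n(z)=z$ for some $n\geqslant1$, and preperiodic if its orbit
is finite. The groups of $n$--th roots of unity and of all roots of unity are
$\mu_n$ and $\mu_\infty$, and we fix an isomorphism
$\varepsilon:\Q/\Z\to\mu_\infty$. If $S$ is a set of prime numbers, an
\emph{$S$--number} is a positive integer with all its prime factors in $S$, and
$\mu_{S^\infty}$ is the union of the $\mu_n$ over all $S$--numbers $n$. We
write $K_\q$ for the completion at a prime $\q$ of $K$, $v_\ell$ for the
$\ell$--adic valuation, and $\sharp$ for cardinality. Conjugates are always
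taken over $K$.

\section{Compatible radicals and their reductions}\label{sec-radicals}

\subsection{Choosing a good system of radicals}

Let $\iota:\Q^r\to\Kb^\times$ be an injective homomorphism with
$\iota(\Z^r)\subset K^\times$. We put
$$K_n=K\big(\iota(\tfrac1n\Z^r)\big)\,,\qquad R=\bigcup_n K_n\,,\qquad
\Omega=R(\mu_\infty)\,,\qquad \GG=\Gal(\Omega/K)\,.$$
For a set of primes $S$, let $R_S$ be the union of the $K_n$ over all
$S$--numbers $n$. An element $g\in\GG$ is described by the pair
$(b,h)\in\Zh^r\times\Zh^\times$ for which
$$g(\iota(t))=\iota(t)\,\varepsilon(b\cdot t)\quad(t\in\Q^r)\,,\qquad
g(\zeta)=\zeta^h\quad(\zeta\in\mu_\infty)\,.$$
The group law is $(b,h)(b',h')=(b+hb',hh')$. We call $(b,1)$ the translation by
$b$. Note that
\begin{equation}\label{comm}
\text{the commutator of $(b',h)$ and $(b,1)$ is the translation by $(h-1)b$.}
\end{equation}

\begin{defi}
The pair $(K,\iota)$ is \emph{full} if $\GG$ contains all translations.
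\end{defi}

For a full pair we have $\GG=\Zh^r\rtimes H$, where $H=\Gal(K(\mu_\infty)/K)$
is open in $\Zh^\times$. Consequently
$$\Gal(\Omega/K_n)=n\Zh^r\rtimes H\,,\qquad [K_n:K]=n^r\,,\qquad
\Gal(\Omega/R)=\{0\}\rtimes H\,.$$
Moreover, every homomorphism $\iota':\Q^r\to\Kb^\times$ which agrees with
$\iota$ on $\Z^r$ equals $g\circ\iota$ for some $g\in\GG$. Indeed,
$\iota'/\iota$ is a homomorphism $(\Q/\Z)^r\to\mu_\infty$, so it has the form
$t\mapsto\varepsilon(b\cdot t)$.

\begin{lem}\label{full}
Let $\Gamma\subset\Kb^\times$ have finite rank, and let $T$ be the set of prime
orders of elements of $\Gamma$. There are a finite extension $K'$ of $K$ and a
full pair $(K',\iota)$ such that
$\Gamma\subseteq\mu_{T^\infty}\cdot\iota(\Q^r)$. The values of $\iota$ are
roots of elements of $\Gamma$, and $K'$ is generated over $K$ by such roots. If
$\Gamma$ has finite torsion, we may also require
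$K(\Gamma)\subseteq K'(\iota(\Q^r))$.
\end{lem}
\begin{proof}
Let $\mu$ be the torsion subgroup of $\Gamma$ if this is finite, and
$\mu_{T^\infty}$ otherwise. Then $\mu$ is the torsion subgroup of $\mu\Gamma$.
It is finite or divisible, so $\mu\Gamma=\mu\times\Gamma_0$ with $\Gamma_0$
torsion--free. Since $\Kb^\times$ is divisible, the inclusion of $\Gamma_0$
extends to a homomorphism $\iota$ on $\Gamma_0\otimes\Q\cong\Q^r$, which is
necessarily injective. Enlarge $K$ so that it contains $\iota(\Z^r)$, and also
$\mu$ if this is finite.

By Kummer theory the ratio $n^r/[K_n(\mu_m):K(\mu_m)]$ is bounded for all
$n\mid m$, see \cite{Ribet} or \cite[Theorem 1.1]{PS}. So the translations in
$\GG$ form an open subgroup of $\Zh^r$, which contains $N\Zh^r$ for some $N$.
The pair formed by $K_N$ and $t\mapsto\iota(t/N)$ is then full.
\end{proof}

From here to the end of Section~\ref{sec-pairs}, we fix a full pair
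$(K,\iota)$ and write $G=\iota(\Z^r)$.

\subsection{Embeddings into completions}

We only consider primes $\q$ of $K$ at which all elements of $G$ are units.

\begin{lem}\label{embed}
Let $\q$ lie over the prime number $q$, and let $S$ be a (possibly infinite)
set of primes not dividing $q\cdot\sharp(G\bmod\q)$. Then there is a
$K$--embedding of $R_S$ into $K_\q$.
\end{lem}
\begin{proof}
The units of $K_\q$ whose reduction lies in $(G\bmod\q)$ form a profinite
abelian group whose order is prime to $S$. This group is uniquely divisible by
every $S$--number. Hence the restriction of $\iota$ to $\Z^r$ extends to a
homomorphism $\iota':\Z[S^{-1}]^r\to K_\q^\times$. Its values are algebraic, so
after embedding $\Kb$ into an algebraic closure of $K_\q$ we may view them in
$\Kb^\times$ and extend $\iota'$ to $\Q^r$. By fullness $\iota'=g\circ\iota$
for some $g\in\GG$, and $g$ maps $R_S$ into $K_\q$.
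\end{proof}

For one prime $\ell$, Debry and Perucca \cite{DP} describe by splitting
conditions the primes $\q$ with $\ell\nmid\sharp(G\bmod\q)$, and they compute
their density. We use the same splitting conditions for several primes at once.

\begin{lem}\label{primes}
Let $S$ be a finite set of primes. There are infinitely many $\q$ such that
$\sharp(G\bmod\q)$ is divisible by no element of $S$.
\end{lem}
\begin{proof}
For $t\geqslant1$, let $h\in\Zh^\times$ have component $1+\ell^t$ at each
$\ell\in S$ and component $1$ elsewhere. Choose $t$ so large that $h\in H$, and
put $m=\prod_{\ell\in S}\ell^t$. By the Chebotarev Density Theorem, infinitely
many $\q$ have Frobenius conjugate to $(0,h)$ in the Galois extension
$K_m(\mu_{m^2})/K$. For these, the size of the multiplicative group of the
residue field has $\ell$--adic valuation exactly $t$ for each $\ell\in S$.
Since $(0,h)$ fixes $K_m$, the elements of $G$ are $m$--th powers modulo $\q$.
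Their orders are therefore prime to $S$.
\end{proof}

\subsection{Intersection with torsion fields}

The next lemma will take care of the special maps.

\begin{lem}\label{torsion}
Let $K'$ be a finite extension of $K$, and let $A$ be the multiplicative group
or an elliptic curve over $K'$. Then $R\cap K'(A_{\mathrm{tors}})$ is a number
field.
\end{lem}
\begin{proof}
The field $L=K'(A_{\mathrm{tors}})$ contains $\mu_\infty$. For every $a$ in
some open subgroup of $\Zh^\times$, there is a central element of $\Gal(L/K')$
which acts on $\mu_\infty$ with exponent $a^2$. This is clear for the
multiplicative group. For an elliptic curve, the Galois image contains an open
group of homotheties \cite{Serre72}, and we apply the Weil pairing.

Choose such an $a$ whose components are equal to $2$ at almost all primes and
are never $\pm1$. Then $a^2-1$ generates an open ideal $N_1\Zh$. Lift the
central element to $g\in\Gal(\Kb/K')$. The image of $\Gal(\Kb/K')$ in $\GG$ is
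open, so it contains the translations by $N_2\Zh^r$ for some $N_2$. The
commutators of $g$ with lifts of these translations fix $L$, and by
\eqref{comm} they induce all translations by $N_1N_2\Zh^r$. Thus $R\cap L$ is
fixed by these translations and by $\{0\}\rtimes H$, so it lies in
$K_{N_1N_2}$.
\end{proof}

\section{A parameter describing the wild ramification}\label{sec-level}

Fix a prime number $\ell$, a place $v$ of $K$ over $\ell$, and an embedding of
$\Kb$ into the completed algebraic closure $\C_v$ of $K_v$, with absolute value
$|\cdot|$. In this section we obtain a congruence which holds for a positive
proportion of the conjugates of a point. The use of deep ramification groups
for this purpose comes from the work on height gaps
\cite{AD,Habegger,Amoroso}. For $\ell$--adic Lie extensions see \cite{CDPT} and
\cite{Heights}; the latter uses Sen's theorem and the small conjugacy classes
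of deep inertia elements, as we do.

\subsection{The level}

We view $\Z_\ell$ and $\Z_\ell^\times$ as direct factors of $\Zh$ and
$\Zh^\times$. Choose $n_0\geqslant2$ with $1+\ell^{n_0}\Z_\ell\subseteq H$, and
for $n\geqslant n_0$ put
$$U_n=U_{\ell,n}=\ell^n\Z_\ell^r\rtimes(1+\ell^n\Z_\ell)\,.$$
This is a normal subgroup of $\GG$. Its fixed field is the union of the fields
$K_N(\mu_N)$ with $v_\ell(N)\leqslant n$. We have $[U_n:U_{n+1}]=\ell^{r+1}$,
and the $\ell$--th power of an element of $U_n$ lies in $U_{n+1}$.

Let $P\subset\Gal(\Kb/K)$ be the wild inertia group at $v$, which is a
pro--$\ell$ group. If $\ell\nmid N$, the extension $K_N(\mu_N)/K$ is at most
tamely ramified at $v$. So the image of $P$ in $\GG$ lies in
$\Z_\ell^r\rtimes\Z_\ell^\times$. Since $P$ acts on $\mu_{\ell^\infty}$ through
an infinite group, we can fix
$$\sigma\in P\quad\text{with image}\quad(b_\sigma,h_\sigma)\in U_{n_0}\,,
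\qquad h_\sigma\neq1\,.$$
We write $a=v_\ell(h_\sigma-1)$. The orbits of $\sigma$ on $\PP^1(\Kb)$ have
sizes that are powers of $\ell$.

\begin{defi}
The \emph{level} of $z\in\PP^1(\Omega)$ is the least integer $m\geqslant0$ such
that $\sigma^{\ell^m}$ fixes all conjugates of $z$.
\end{defi}

\begin{lem}\label{level}
If $z$ has level $m$, then $U_{m+2a}$ fixes all conjugates of $z$.
\end{lem}
\begin{proof}
The elements of $\GG$ which fix all conjugates of $z$ form a closed normal
subgroup $\mathcal N$ containing $\sigma^{\ell^m}$. We have
$v_\ell(h_\sigma^{\ell^m}-1)=m+a$, so by \eqref{comm} the group $\mathcal N$
contains the translations by $\ell^{m+a}\Z_\ell^r$. It also contains
$\sigma^{\ell^{m+a}}$, whose image lies in $U_{m+a}$. Removing the translation
part, we get $(0,h_\sigma^{\ell^{m+a}})\in\mathcal N$. Finally,
$h_\sigma^{\ell^{m+a}}$ generates $1+\ell^{m+2a}\Z_\ell$ topologically.
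\end{proof}

\subsection{Congruences between conjugates}

For $u>0$, let $P^u\subseteq P$ be the ramification group in the upper
numbering, see \cite[Chapter IV]{SerreLF}, and let $I^u$ be its image in $\GG$.
Let $I$ be the image of $P$, and let $e$ be the absolute ramification index of
$v$. We apply Sen's theorem \cite{Sen} to the $\ell$--adic Lie extension
generated over $K_v$ by $\mu_{\ell^\infty}$ and the fields $K_{\ell^n}$. It
gives a constant $c\geqslant0$ such that
\begin{equation}\label{sen}
I^{ne+c}\subseteq I\cap U_n\subseteq I^{ne-c}\qquad
\text{for all sufficiently large $n$.}
\end{equation}

\begin{prop}\label{congruence}
For every $j\geqslant1$ there are constants $\kappa\geqslant1$ and $0<\rho<1$
with the following property. Let $\mathcal A\subset\Kb$ be a finite set, and
let $z\in\Omega$ have level $m$, where $m$ is sufficiently large in terms of
$j$ and $\mathcal A$. Put $\tau=\sigma^{\ell^{m-j}}$. Then for every integer
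$i$:
\begin{itemize}
\item[(a)] We have $|\tau^ix-x|\leqslant\rho\,|x-\alpha|$ for all conjugates
$x$ of $z$ and all $\alpha\in\mathcal A$.
\item[(b)] Among the conjugates of the pair $(z,\tau^iz)$, a proportion at
least $1/\kappa$ has the form $(x,\tau^ix)$.
\end{itemize}
\end{prop}

It is essential for us that $\kappa$ and $\rho$ do not depend on $\mathcal A$.

\begin{proof}
Choose an integer $c'$ with $c'e\geqslant2c+1$, let $\varpi$ be a uniformizer
of $K_v$, and put
$$\kappa=[U_{m-j-c'}:U_{m+2a}]=\ell^{(r+1)(j+c'+2a)}\,,\qquad
\rho=|\varpi|^{1/\kappa}\,.$$

(a) Let $u=(m-j)e-c$. The image of $\tau$ lies in $I\cap U_{m-j}$, so by
\eqref{sen} some $\tau'\in P^u$ agrees with $\tau$ on $\Omega$. Since
$u-1\geqslant(m-j-c')e+c$, we also have $I^{u-1}\subseteq U_{m-j-c'}$.

Let $E/K_v$ be the finite Galois extension generated by the conjugates of $z$
and of the elements of $\mathcal A$, and let $\Delta$ be its group. For $m$
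large, we have $u>1$ and $P^{u-1}$ fixes the conjugates of the elements of
$\mathcal A$. Its image $\Delta^{u-1}$ then acts faithfully on the conjugates
of $z$, so Lemma~\ref{level} gives $\sharp\Delta^{u-1}\leqslant\kappa$. In the
lower numbering we have $\Delta^u=\Delta_{\psi(u)}$, where
$$\psi(u)=\int_0^u[\Delta^0:\Delta^w]\,dw\geqslant[\Delta^0:\Delta^{u-1}]
\geqslant\frac{\sharp\Delta^0}{\kappa}\,.$$
For $g\in\Delta_{\psi(u)}$ and $y\in E^\times$, the normalized valuation of
$g(y)/y-1$ in $E$ is at least $\psi(u)$: this holds for units and for a
uniformizer, and hence in general. As $\sharp\Delta^0$ is the ramification
index of $E/K_v$, we obtain $|g(y)-y|\leqslant\rho|y|$ for all $y\in E$. Now
take $g=(\tau')^i$ and $y=x-\alpha$, and recall that $\tau'$ fixes $\alpha$.

(b) All conjugates of the image of $\tau$ in $\GG$ lie in $U_{m-j}$. Hence the
elements $g\in\GG$ which commute with $\tau$ modulo $U_{m+2a}$ form a subgroup
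of index at most $\kappa$. For these, Lemma~\ref{level} gives
$g(z,\tau^iz)=(gz,\tau^igz)$.
\end{proof}

\section{The distribution of pairs of conjugates}\label{sec-pairs}

Let $X=\PP^1\times\PP^1$, with coordinates $x,y$. A sequence in $X(\Kb)$ is
\emph{generic} if every curve contains only finitely many of its terms. We work
with Berkovich spaces over $\C_v$. Let $\lambda$ be the canonical probability
measure of $f$ on $\PP^{1,\mathrm{an}}$, and let $\nu$ be that of $f\times f$
on $X^{\mathrm{an}}$. We use three known facts.
\begin{itemize}
\item[(i)] The Galois orbits of a generic sequence of preperiodic points of
$f\times f$ are equidistributed with respect to $\nu$. This is a case of Yuan's
theorem \cite[Theorem 3.7]{Yuan}.
\item[(ii)] The image of $\nu$ under
$X^{\mathrm{an}}\to\PP^{1,\mathrm{an}}\times\PP^{1,\mathrm{an}}$ is
$\lambda\times\lambda$, see \cite[Section 2]{CL}. (For metrics given by a
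product of two models this holds because the components of the special fibre
are products of components. The canonical metric is a uniform limit of such
metrics.)
\item[(iii)] Either $\lambda$ has no atoms, or $f$ has good reduction in some
coordinate $(x-\alpha)/\beta$ with $\alpha\in\Kb$ and $\beta\in\Kb^\times$, see
\cite[Th\'eor\`eme E]{FRL}. In the second case the canonical metrics come from
the standard models for this coordinate, so $\lambda$ and $\nu$ are the Dirac
masses at the corresponding Gauss points.
\end{itemize}

\begin{prop}\label{nongeneric}
Fix integers $j\geqslant1$ and $i$. Let $z_k\in\Omega$ be periodic points of
$f$ whose levels $m_k\geqslant j$ tend to infinity, and put
$\tau_k=\sigma^{\ell^{m_k-j}}$. Then the sequence $(z_k,\tau_k^iz_k)$ is not
generic.
\end{prop}
\begin{proof}
Suppose that it is, and take $\kappa$ and $\rho$ from
Proposition~\ref{congruence}. For a finite set $\mathcal A\subset\Kb$, let
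$C_{\mathcal A}$ be the complement in $X^{\mathrm{an}}$ of the open set
$$\{\xi\in\mathbb A^{2,\mathrm{an}}:\ |x-y|_\xi>\rho\,|x-\alpha|_\xi\
\text{ for some }\alpha\in\mathcal A\}\,.$$
For large $k$, Proposition~\ref{congruence} shows that $C_{\mathcal A}$
contains a proportion at least $1/\kappa$ of the $k$--th Galois orbit. As
$C_{\mathcal A}$ is closed, (i) gives $\nu(C_{\mathcal A})\geqslant1/\kappa$.
By (ii) and (iii) the complement of $\mathbb A^{2,\mathrm{an}}$ has measure
zero. Letting $\mathcal A$ exhaust the countable set $\Kb$, we find that
$$C=\{\xi\in\mathbb A^{2,\mathrm{an}}:\ |x-y|_\xi\leqslant\rho\,|x-\alpha|_\xi\
\text{ for all }\alpha\in\Kb\}$$
satisfies $\nu(C)\geqslant1/\kappa$.

Let $\xi\in C$. Since $\rho<1$, we have $|y-\alpha|_\xi=|x-\alpha|_\xi$ for all
$\alpha\in\Kb$, and by density for all $\alpha\in\C_v$. A point of the
Berkovich affine line is determined by its values on linear polynomials, so the
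two projections of $\xi$ coincide. If $\lambda$ has no atoms, the diagonal has
measure zero for $\lambda\times\lambda$, and (ii) gives $\nu(C)=0$. Otherwise
$\nu$ is the Dirac mass at the Gauss point in (iii). At that point
$|x-y|=|\beta|=|x-\alpha|$, so again $\nu(C)=0$. This is a contradiction.
\end{proof}

\section{Curves with a cyclic symmetry}\label{sec-curves}

For $M\geqslant2$, consider the commuting endomorphisms of $(\PP^1)^M$ given by
\begin{align*}
F(x_0,\ldots,x_{M-1})&=(f(x_0),\ldots,f(x_{M-1}))\,,\\
s(x_0,\ldots,x_{M-1})&=(x_1,\ldots,x_{M-1},x_0)\,.
\end{align*}
The curves which are periodic under $F$ are the subject of \cite{MS,Pakovich},
and equidistribution is used in \cite{GNY} to study the curves with infinitely
many preperiodic points. We do not need these results, because our curves have
the additional symmetry $s$.

\begin{prop}\label{curves}
Let $M\geqslant2d$, and let $Z\subset(\PP^1)^M$ be a non-empty finite union of
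irreducible curves over $\Kb$ with $F(Z)=Z$. Suppose that $s$ maps each of
these curves to itself and has order $M$ on it. Then $f$ is special.
\end{prop}
\begin{proof}
The map $F$ permutes the components of $Z$. Taking one cycle and normalizing,
we obtain smooth projective curves and non-constant morphisms
$$Y_0\longrightarrow Y_1\longrightarrow\cdots\longrightarrow Y_n=Y_0$$
which commute with $s$. Call $g$ their composite. No coordinate is constant on
$Y_0$, because $s$ permutes the coordinates transitively. Thus $\pi=x_0$ is
non-constant, and it satisfies $\pi\circ g=f^n\circ\pi$. In particular
$\deg g=d^n\geqslant2$, so $Y_0$ has genus at most $1$. If the genus is $1$
then $f$ is special.

Otherwise all the $Y_i$ have genus $0$, being dominated by $Y_0$. On each of
them $s$ has exactly two fixed points, and all its other orbits have $M$
elements. Let $\varphi:Y\to Y'$ be one of the above morphisms, and let $\delta$
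be its degree. We claim that $\varphi$ has fewer than $2d$ branch points.

The function field of $Y$ is generated by the $x_k$, and the subfield
corresponding to $Y'$ is generated by the $f(x_k)$. So $Y\to Y'$ is the
compositum of covers $C_k\to Y'$ of degrees $d_k\leqslant d$, where $C_k$ is
obtained by adjoining $x_k$. A compositum of covers which are unramified over a
point is unramified over it. Hence a branch point $w$ of $\varphi$ is a branch
point of some $C_k\to Y'$. It has at most $d_k-1$ preimages in $C_k$, and
therefore
$$\sharp\varphi^{-1}(w)\leqslant(d_k-1)\frac{\delta}{d_k}
\leqslant\delta-\frac{\delta}{d}\,.$$
If there are $B$ branch points, the Riemann--Hurwitz formula gives
$$2\delta-2=\sum_w\big(\delta-\sharp\varphi^{-1}(w)\big)
\geqslant\frac{B\delta}{d}\,,$$
which proves the claim.

The set of branch points is stable under $s$ and has fewer than $M$ elements,
so it consists of fixed points of $s$. If $\delta>1$, the Riemann--Hurwitz
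formula now shows that $\varphi$ is totally ramified over both fixed points.
For any $\delta$, each of the two fixed points in $Y'$ thus has a unique
preimage, and these preimages are the two fixed points in $Y$.

Choose a coordinate $u$ on $Y_0$ in which the fixed points are $0$ and
$\infty$. We have shown that $g^{-1}\{0,\infty\}=\{0,\infty\}$, so $g(u)$ is a
constant multiple of $u^{\pm d^n}$. Rescaling $u$ makes the constant equal to
$1$.
\end{proof}

\section{The finiteness theorems}\label{sec-proofs}

\subsection{Boundedness of the level}

\begin{prop}\label{bounded}
Let $(K,\iota)$ be a full pair and suppose that $f$ is not special. For every
prime $\ell$ there is an integer $n_\ell$ such that $U_{\ell,n_\ell}$ fixes all
periodic points of $f$ in $\PP^1(\Omega)$.
\end{prop}
\begin{proof}
By Lemma~\ref{level} it suffices to bound the levels of these points. Suppose
that they are unbounded, and choose $j\geqslant 1$ with $M=\ell^j\geqslant2d$.

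Call a point of level $m$ \emph{maximal} if its orbit under $\sigma$ has
$\ell^m$ elements. Every point has a maximal conjugate. For $k\geqslant j$, let
$\mathcal Y_k\subset(\PP^1)^M$ be the set of the tuples
\begin{equation}\label{tuple}
(z,\tau z,\ldots,\tau^{M-1}z)\,,\qquad\tau=\sigma^{\ell^{m-j}}\,,
\end{equation}
where $z\in\Omega$ is a maximal periodic point of level $m\geqslant k$. This
set is not empty. The entries of \eqref{tuple} are distinct, and $\tau^Mz=z$.
The map $f$ permutes the periodic points in $\PP^1(\Omega)$ and commutes with
the Galois action. So it preserves levels and maximality, and
$F(\mathcal Y_k)=\mathcal Y_k$.

The Zariski closures of the $\mathcal Y_k$ over $\Kb$ form a decreasing
sequence. For large $k$ they are all equal to one non-empty closed set $Z$, and
$F(Z)=Z$. Let $Y$ be an irreducible component of $Z$. Then $Y\cap\mathcal Y_k$
is dense in $Y$ for every $k$. The coordinate $x_0$ is not constant on $Y$,
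since it takes values of arbitrarily large level.

If $\dim Y\geqslant2$, then for some $i$ the map
$(x_0,x_i):Y\to\PP^1\times\PP^1$ is dominant. There are countably many curves
over $\Kb$, so we can choose one point in each $Y\cap\mathcal Y_k$ in such a
way that the images form a generic sequence. This contradicts
Proposition~\ref{nongeneric}. Hence $Y$ is a curve.

The curve $Y$ is defined over a number field, and $\sigma^{\ell^{k-j}}$ fixes
that field for large $k$. For a tuple \eqref{tuple} in $Y\cap\mathcal Y_k$, the
automorphism $\tau$ therefore preserves $Y$, and it has the same effect on the
tuple as $s$. By density $s(Y)=Y$. The order of $s$ on $Y$ is $M$ because the
entries of \eqref{tuple} are distinct. Proposition~\ref{curves} now says that
$f$ is special, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Apply Lemma~\ref{full} to $\Gamma=G$, obtaining a full pair $(K',\iota)$. Its
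field $\Omega$ contains all the fields $K(\sqrt[n]{G})$. For some integer $N_1$
we have $K'\subseteq K(\sqrt[N_1]{G})$ and $\iota(N_1\Z^r)\subseteq G$. By
Proposition~\ref{bounded}, every periodic point in $\PP^1(\Omega)$ is defined
over $K'_N(\mu_N)$ for some $N$ with $v_\ell(N)\leqslant n_\ell$. This field
lies in $K(\sqrt[N_1N]{G})$, so we may take $t=n_\ell+v_\ell(N_1)+1$.
\end{proof}

\subsection{Passing to a local field}

The following fact is well known.

\begin{lem}\label{local}
Suppose that $f$ has good reduction at $\q$, and let $E$ be a finite extension
of $K_\q$. Then $f$ has only finitely many preperiodic points in $\PP^1(E)$.
\end{lem}
\begin{proof}
The periods of the periodic points in $\PP^1(E)$ are bounded, by results of
Morton--Silverman and Zieve, see \cite[Theorems 2.21 and 2.28]{Silverman}. So
these points form a finite set $W$. The set $W'$ of the points of
$\PP^1(E)\setminus W$ which map into $W$ is finite too.

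Suppose that there are infinitely many preperiodic points. Then for every
$k\geqslant1$ some $z_k\in\PP^1(E)$ first enters $W$ after $k$ steps. By
compactness, there are $k<k'$ such that the chordal distance between $z_k$ and
$z_{k'}$ is smaller than the distance between $W$ and $W'$. However
$f^{k'-1}$ maps $z_k$ into $W$ and $z_{k'}$ into $W'$. This is impossible,
because a map with good reduction does not increase chordal distances
\cite[Theorem 2.17]{Silverman}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Lemma~\ref{full} we may enlarge $K$ and assume that $(K,\iota)$ is a full
pair with $K(\Gamma)\subseteq R(\mu_{T^\infty})$, where $T$ is finite. Choose a
prime $\q$, lying over $q$, at which $f$ has good reduction and the elements of
$G=\iota(\Z^r)$ are units. Let $S$ be the finite set formed by $T$ and by the
prime factors of $q\cdot\sharp(G\bmod\q)$, and let $S'$ be the set of all other
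primes. With $n_\ell$ as in Proposition~\ref{bounded}, put
$$N=\prod_{\ell\in S}\ell^{n_\ell}\,,\qquad L=R_{S'}\cdot K_N(\mu_N)\,.$$

The group $\Gal(\Omega/L)$ consists of the $(b,h)\in\GG$ such that
$b\equiv0$ and $h\equiv1$ modulo $N$, and such that $b$ has component $0$ at
the primes of $S'$. It is generated by the groups $U_{\ell,n_\ell}$ for
$\ell\in S$, together with the elements $(0,h)\in\GG$ such that $h$ has
component $1$ at the primes of $S$. The former fix all periodic points in
$\PP^1(\Omega)$, and the latter fix $R(\mu_{T^\infty})$. So the periodic points
in $\PP^1(K(\Gamma))$ lie in $\PP^1(L)$.

By Lemma~\ref{embed} the field $R_{S'}$ embeds into $K_\q$. Its finite
extension $L$ then embeds into a finite extension of $K_\q$, and we apply
Lemma~\ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Lemma~\ref{full} we may assume that $(K,\iota)$ is a full pair, and it
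suffices to prove finiteness in $\PP^1(R)$.

Suppose first that $f$ is special, with $Y$, $g$ and $\pi$ as in the
definition. As $\pi$ is finite and surjective, each preperiodic point of $f$ is
the image of a preperiodic point of $g$. If $g$ is a power map, its preperiodic
points are $0$, $\infty$ and the roots of unity. If $Y$ has genus $1$, then $g$
has a fixed point because its degree is at least $2$. With this point as origin
$g$ is an isogeny. The endomorphisms $g^k-g^{k'}$ with $k\neq k'$ are non-zero,
so the preperiodic points of $g$ are torsion points. In both cases all
preperiodic points of $f$ are defined over a field $K'(A_{\mathrm{tors}})$ as
in Lemma~\ref{torsion}. Those in $\PP^1(R)$ are thus defined over one number
field, and Northcott's theorem applies.

Now suppose that $f$ is not special. By Theorem~\ref{thm2}, applied to
$\iota(\Q^r)$, there are finitely many periodic points in $\PP^1(R)$. Choose a
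finite set of primes $S$, containing all primes up to $d$, such that they lie
in $\PP^1(R_S)$.

The field $R$ is the union of the fields $R_SK_n$ with $n$ prime to $S$, and
$[R_SK_n:R_S]=n^r$. Hence an element of $R$ of degree at most $d$ over $R_S$
belongs to $R_S$. In particular, if $z\in\PP^1(R)$ and $f(z)\in\PP^1(R_S)$,
then $z\in\PP^1(R_S)$. By induction, all preperiodic points in $\PP^1(R)$ lie
in $\PP^1(R_S)$.

By Lemma~\ref{primes} there is a prime $\q$ of good reduction for $f$, not
lying over $S$, at which the reduction of $\iota(\Z^r)$ has size prime to $S$.
Lemma~\ref{embed} embeds $R_S$ into $K_\q$, and Lemma~\ref{local} finishes the
proof.
\end{proof}

\section{Special cases and examples}\label{sec-examples}

\subsection{Adjoining all roots of unity}

Dvornicich and Zannier \cite[Theorem 2]{DZ} prove that a polynomial over a
number field $K$ has finitely many preperiodic points in $K(\mu_\infty)$,
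unless it is conjugate to a power map or, up to sign, to a Chebyshev
polynomial. For periodic points this extends as follows.

\begin{cor}
Let $G\subset K^\times$ be finitely generated, let $S$ be a finite set of
primes, and let $f\in K[x]$ be a polynomial which is not special. Then $f$ has
only finitely many periodic points in the field generated by $\mu_\infty$ and
by the fields $K(\sqrt[n]{G})$ for all $S$--numbers $n$.
\end{cor}
\begin{proof}
After enlarging $K$ and $S$, the given field lies in $R_S(\mu_\infty)$ for a
full pair $(K,\iota)$. A periodic point in this field is fixed by the
translations whose components at $S$ vanish. By Proposition~\ref{bounded} it is
also fixed by the translations by $\ell^{n_\ell}\Z_\ell^r$ for $\ell\in S$. So
it lies in $K_N(\mu_\infty)$, where $N=\prod_{\ell\in S}\ell^{n_\ell}$, and we
apply the theorem of Dvornicich and Zannier over $K_N$.
\end{proof}

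Our method does not cover the union of the fields $\Q(\mu_p,\sqrt[p]{2})$ over
all primes $p$. Theorem~\ref{thm3} gives no information on it, and the roots of
unity prevent an embedding into a local field.

\subsection{Examples}

\begin{exa}
The special maps cannot all be included in Theorems~\ref{thm2} and \ref{thm3}.
For instance, every root of unity whose order is a power of $3$ is periodic for
$x^2$.
\end{exa}

\begin{exa}
Theorem~\ref{thm1} fails for some torsion--free groups of infinite rank. Let
$\zeta_n$ have order $n$. Choose integers $k_n$ inductively so that
$k_n+\zeta_n$ is non-zero and its norm has a prime factor which divides none of
the earlier norms. These numbers are multiplicatively independent, so they
generate a torsion--free group $\Gamma$. However $\Q(\Gamma)$ contains
$\mu_\infty$.
\end{exa}

\begin{exa}
We return to $f=x^2-1$ and to the real field $R$ of the introduction. Since $R$
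is real, its subfields are generated by numbers $2^s3^t$, and they correspond
to the subgroups of $(\Q/\Z)^2$ through $(s,t)$, see \cite{GH}.

The polynomial $f^n(x)-x$ is monic and its derivative is $1$ modulo $2$. So a
finite periodic point is an algebraic integer which generates a field
unramified at $2$. A number field in $R$ which is unramified at $2$ contains no
$2^s3^t$ with $s\notin\Z$, and it does not contain $\sqrt3$. It is therefore
$\Q(\sqrt[n]{3})$ with $n$ odd, and it embeds into $\Q_2$. On each residue
class of $\Z_2$ the map $f$ strictly decreases distances, so each class
contains at most one periodic point. Thus the periodic points in $R$ are $0$
and $-1$.

Taking preimages we find $1$ and then $\pm\sqrt2$. The preimages of $-\sqrt2$
are not real, and those of $\sqrt2$ are the square roots of $1+\sqrt2$. The
quadratic extensions of $\Q(\sqrt2)$ in $R$ are generated by the square roots
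of $3$, $\sqrt2$ and $3\sqrt2$. These three numbers have norms $9$, $-2$ and
$-18$. The norm of $1+\sqrt2$ is $-1$, which differs modulo rational squares
from these and from $1$. So $1+\sqrt2$ is not a square in $R$, and the
preperiodic points of $x^2-1$ in $R$ are $0$, $\pm1$ and $\pm\sqrt2$.
\end{exa}

\end{document}
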